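\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}{Corollary}[section]
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title{Spencer's theorem and the binary perceptron:\\ Glauber dynamics can find solutions from every start}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Subgaussian vector balancing was recently achieved by an explicit Ising model with rapidly mixing Glauber dynamics. For square matrices with bounded entries, however, that guarantee is a factor $\sqrt{\log n}$ above Spencer's bound. The colourings that meet Spencer's bound can be hostile to local moves: for a random matrix they are the solutions of a binary perceptron, and almost all of them are isolated. We prove that single flips reach such colourings nevertheless. For every $A\in[-1,1]^{m\times n}$ we give an explicit convex potential whose Gibbs measure concentrates on colourings of discrepancy $O(\sqrt{n\log(e+m/n)})$, and whose Glauber dynamics has relaxation time $O(n)$ and mixes in $O(n^{1+\veps}\log n)$ steps from every start. The construction also samples exact solutions of the symmetric and asymmetric binary perceptrons, at every margin and small constant density. In that regime it answers a question of Straziota, Demyanenko, Baldassi and Lucibello. As a consequence, the Spencer colourings of every matrix contain a connected cluster of diameter $n$ and size $2^{(1-\veps)n-1}$.
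\end{abstract}

\section{Introduction}

Discrepancy minimization asks for signs that balance many linear forms at once. Spencer \cite{Spe85} proved that every $A\in[-1,1]^{m\times n}$ has a colouring $x\in\{\pm1\}^n$ with
\begin{equation}\label{e:spencer}
\|Ax\|_\infty\le C\sqrt{n\log(e+m/n)}.
\end{equation}
For $m=n$ this saves a factor $\sqrt{\log n}$ over a random colouring. Bansal \cite{Ban10} gave the first efficient algorithm, and many others followed, for instance \cite{LM15,LRR17,PV23}. These algorithms move through fractional colourings and fix the signs gradually.

The binary perceptron is the average-case counterpart. Let $G$ be an $m\times n$ matrix of independent uniform signs, and call $m/n$ the density. The symmetric model (SBP) of \cite{APZ19} and the classical asymmetric model (ABP) have solution sets
\[
\tilde S(G)=\{x\in\{\pm1\}^n:\|Gx\|_\infty\le\kappa\sqrt n\},\qquad
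S(G)=\{x\in\{\pm1\}^n:\min_j(Gx)_j\ge\kappa\sqrt n\}.
\]

The question in this paper is whether an explicit Gibbs measure on the cube can live on these colourings and still be sampled by flipping one sign at a time. The closest result is due to Guo, Spielman and Zhang \cite{GSZ26}. They give a rapidly mixing Ising model under which a signed sum of vectors is subgaussian. For $m=n$ this yields discrepancy $O(\sqrt{n\log n})$. We know of no earlier rapidly mixing single-site dynamics for an explicit measure that attains \eqref{e:spencer}.

Random instances show the difficulty. At every positive density below capacity, almost all SBP solutions are isolated \cite{PX21,ALS21}, and stable algorithms cannot sample them uniformly \cite{EG24}. For the ABP, Horner \cite{Hor92} predicted that annealing on the number of errors gets trapped. The first version of \cite{SDBL25} left open the design of an efficiently samplable measure that enforces all constraints of the binary perceptron. A later version proposes a logarithmic barrier, on the basis of replica computations and experiments.

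We answer the question for every matrix. The proof does not use Spencer's theorem, so it also reproves it. For both perceptrons we obtain an explicit measure on exact solutions, with nearly full entropy, that Glauber dynamics samples from every start at small constant density. We also show that the colourings satisfying \eqref{e:spencer} always contain an exponentially large cluster of diameter $n$. A cluster of diameter $n$ was shown to exist for random matrices of low density by Abbe, Li and Sly \cite{ALS22}, following numerical evidence in \cite{BILSZ15}.

Our contribution concerns local dynamics and the geometry of the solutions. It does not improve the best running times, or the densities reached by other perceptron algorithms \cite{BS20,LSZ25}.

\subsection{Landscape description and the multiscale potential}

Here is the idea, informally. A quadratic loss gives the rows Gaussian tails, so some row still reaches $\sqrt{n\log n}$. A hard wall removes the tails but freezes the signs. We use a sequence of increasingly steep soft walls instead. The wall at level $k$ has steepness $\lambda_k$, and it may act only on a total weight $b_k$ of rows. The budget $b_k$ falls much faster than $\lambda_k$ grows, so every coordinate direction has small curvature at \emph{every} point of the cube. Since the rows may be strongly correlated, we also replace each level by its Moreau envelope, which bounds its curvature in all directions.

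These two bounds make the discrete Hessian nearly positive semidefinite. That gives rapid mixing, and also a discrete form of Pr\'ekopa's theorem. We then show inductively that each level leaves so few rows near the next wall that the next budget is enough.

\subsection{The discrepancy and sampling interplay}

The proof combines techniques from both subjects. Rising thresholds enforced on shrinking sets of rows appear in the multiscale majority algorithm of Kim and Roche \cite{KR98} and in its symmetric version in \cite{ALS22}. There the scales are successive rounds on disjoint columns; here they act together in one potential. Softmax potentials are standard in discrepancy \cite{LRR17,PV23}. Akbas and Sra \cite{AS26} bound barrier-weighted partition functions and obtain high-entropy laws on good colourings.

On the sampling side we use the Bochner method of \cite{BCDP06}. Positive definite interactions were exploited with it in \cite{KKO13}; see also \cite{GJMPPS26}. Wang \cite{Wan26} applied it to heat-bath dynamics for Ising models through a two-spin estimate, and Lemma~\ref{l:bochner} is a variant for non-quadratic energies. Chen and Wang \cite{CW26} derived discrete Brascamp--Lieb inequalities by this method. The passage from such an inequality to Pr\'ekopa's theorem is classical \cite{BL76}, and our entropy argument is that of \cite{AJKPV22}. We prove the versions that we need. The new ingredients are the potential, the estimate of its second differences, and the induction over levels.

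\section{Results}

Write $x^i$ for $x$ with coordinate $i$ flipped. The Glauber dynamics of a positive measure $\mu$ on $\{\pm1\}^n$ picks $i$ uniformly and moves to $x^i$ with probability
\[
c_i(x)=\frac{\mu(x^i)}{\mu(x)+\mu(x^i)}.
\]
Fix $\veps\in(0,1)$ throughout.

\begin{defn}[Accessible]
The measure $\mu$ is \emph{accessible} if the following hold.
\begin{enumerate}
\item[(a)] Its Glauber dynamics has spectral gap at least $(1-\veps)/n$.
\item[(b)] For every start and every $\delta\in(0,1)$, the dynamics is within total variation distance $\delta$ of $\mu$ after $C_0n^{1+\veps}\log(2n/\delta)$ steps. Here $C_0$ is an absolute constant.
\item[(c)] $\max_x\mu(x)\le 2^{-(1-\veps)n}$.
\end{enumerate}
\end{defn}

Our main theorem concerns the even convex potential $\Phi$ defined in \eqref{e:Phi} below. It has three parameters $\rho,\lambda,T$, and we always take $\rho=\veps/1000$.

\begin{thm}\label{t:spencer}
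There is $C=C(\veps)$ with the following property. For any $m,n$ and any $A\in[-1,1]^{m\times n}$, let $\lambda=\sqrt{\log(e+m/n)}$ and $T=C\lambda$. Then $\mu\propto e^{-\Phi}$ is accessible, and
\[
\mu\Big(\|Ax\|_\infty>C\sqrt{n\log(e+m/n)}\Big)\le\exp(-n^{1/6}).
\]
\end{thm}

The next theorem treats every margin of both perceptrons.

\begin{thm}\label{t:perceptron}\text{}\\
1. (SBP) For every $\kappa>0$ there are $\lambda\ge1$ and $\tilde\alpha>0$, depending only on $\kappa$ and $\veps$, with the following property. Let $n$ be large, $m\le\tilde\alpha n$, and let $G\in[-1,1]^{m\times n}$ be arbitrary. Then $\mu\propto e^{-\Phi}$, with $A=G$ and $T=\kappa$, is accessible and $\mu(\tilde S(G))\ge1-\exp(-n^{1/7})$. One can take $\tilde\alpha=\kappa^{4+o(1)}$ as $\kappa\to0$.\\
2. (ABP) There is $c=c(\veps)>0$ with the following property. Let $\kappa\in\bR$ be fixed, $m\le cn/(1+\max(\kappa,0))^2$, and let $G$ have independent uniform signs. With probability tending to one, the measure $\mu$ of Section~\ref{s:abp} is accessible and $\mu(S(G))\ge1-\exp(-n^{1/7})$.
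\end{thm}

By the first moment bound, the order $\kappa^{-2}$ in part 2 is optimal as $\kappa\to\infty$. Each step of the dynamics can be simulated to high accuracy in polynomial time. Rejecting the rare non-solutions therefore samples from $\mu$ conditioned on all the constraints.

\begin{defn}[Cluster]
A \emph{cluster} of a set of colourings is a connected component of the subgraph of the hypercube induced by that set.
\end{defn}

\begin{cor}\label{c:cluster}
Let $n$ be large. The set of colourings meeting the bound of Theorem~\ref{t:spencer} has a cluster $\cC$ with $\mu(\cC)=1-o(1)$, $\cC=-\cC$ and $|\cC|\ge2^{(1-\veps)n-1}$. In particular $\cC$ has Hamming diameter $n$. The same holds for $\tilde S(G)$ in Theorem~\ref{t:perceptron}(1).
\end{cor}

\subsection{Open problems}

\begin{ques}
Can Glauber dynamics attain discrepancy $O(\sqrt m)$ when $m\ll n$, or constant discrepancy in the Koml\'os setting?
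\end{ques}
The former would raise $\tilde\alpha$ to order $\kappa^2$, the density reached in \cite{BS20}.
\begin{ques}
Does the dynamics of Theorem~\ref{t:spencer} mix in $O(n\log n)$ steps?
\end{ques}

\section{Multiscale potential}

\subsection{The potential for symmetric constraints}

For $j\in[m]$ let $a_j$ be the $j$-th row of $A$ divided by $\sqrt n$. Put $a_{-j}=-a_j$ and $a_0=0$. Then $|a_j|\le1$, where $|\cdot|$ is the Euclidean norm, and all entries of $a_j$ are at most $n^{-1/2}$ in absolute value. Given $\lambda\ge1$ and $T>0$, define
\[
\lambda_k=2^{k-1}\lambda,\qquad b_k=\frac{\rho^2n}{4^k\lambda_k^4}=64^{1-k}b_1,\qquad T_k=\frac T2\Big(1-\big(\tfrac34\big)^k\Big).
\]
Let $K$ be the number of $k\ge1$ with $b_k\ge1$, and set
\begin{equation}\label{e:Phi}
\Phi(x)=\sum_{k=1}^K\ \min_{w\in\bR^n}\bigg\{\frac{|w|^2}2+b_k\log\bigg(1+\frac{2e^{-\lambda_kT_k}}{b_k}\sum_{j=1}^m\cosh\ip{a_j}{\lambda_kx-w}\bigg)\bigg\}.
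\end{equation}
We call the summands \emph{levels}. The function $\Phi$ is nonnegative, even and convex on $\bR^n$. Each objective is $1$-strongly convex in $w$ and has a $(1+b_k)$-Lipschitz gradient. So gradient descent evaluates $\Phi$ to accuracy $\delta$ in time polynomial in $m$, $n$ and $\log(1/\delta)$.

Another form of a level is more convenient for the proof. Let $b\ge1$, $I\subset[m]$ and $J=I\cup(-I)\cup\{0\}$. For $y\in\bR^J$ with $y_0=\log b$, define
\begin{equation}\label{e:N}
N(y;w,t)=\frac{|w|^2}2+bt-b+\sum_{j\in J}e^{y_j-\ip{a_j}w-t},\qquad M(y)=\min_{w\in\bR^n,\,t\in\bR}N(y;w,t).
\end{equation}
Minimizing over $t$ first shows that level $k$ equals $M(y)$ for
\[
b=b_k,\qquad I=[m],\qquad y_j=\lambda_k(\ip{a_j}x-T_k)\quad(j\ne0).
\]
The function $N$ is coercive in $(w,t)$ with positive definite Hessian. Hence its minimizer $(w,t)$ is unique and smooth in $y$. Let $p_j=e^{y_j-\ip{a_j}w-t}$ at the minimizer. Then
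\begin{equation}\label{e:stat}
w=\sum_{j\in J}p_ja_j,\qquad \sum_{j\in J}p_j=b,\qquad M=\frac{|w|^2}2+bt,\qquad \frac{\partial M}{\partial y_j}=p_j\quad(j\ne0).
\end{equation}
Also $t\ge0$, because $be^{-t}=p_0\le b$.

A \emph{partial potential} $\Psi$ is defined like $\Phi$, except that level $k$ uses an arbitrary set of rows $I_k\subset[m]$. The level is \emph{full} if $I_k=[m]$. Partial potentials are even, and they increase with the sets $I_k$. The minimizer $w_k(x)$ of level $k$ is an odd function of $x$. Given a level and a vector $d\in\bR^J$ with $d_0=0$, we write $\Psi_r$ for the function obtained by replacing $y$ with $y+rd$ at that level. We call $rd$ the \emph{offsets}.

\subsection{The potential for the asymmetric perceptron}\label{s:abp}

Let $S_i$ be the sum of column $i$ of $G$. Let $\chi_i$ be its sign, chosen by a fair coin if $S_i=0$. Among the entries of that column equal to $\chi_i$, choose $|S_i|$ uniformly at random and replace them by $0$. Call the resulting matrix $A$. Put $h_i=\rho\chi_i|g_i|$, where the $g_i$ are independent standard Gaussians. The measure in Theorem~\ref{t:perceptron}(2) is
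\[
\mu(x)\propto\exp\big(-\Phi(x)+\ip hx\big),
\]
where $\Phi$ is built from $A$ as in Theorem~\ref{t:spencer}.

\section{Mixing and log-concavity}

Write $\nabla_if(x)=f(x^i)-f(x)$, and write $\nu(f)$ for the mean of $f$ under $\nu$. For a positive measure $\nu$ with flip probabilities $c_i$, put
\[
v_i=c_i(1-c_i),\qquad Lf=\sum_ic_i\nabla_if,\qquad \cE(f,g)=-\nu(gLf)=\sum_i\nu(v_i\nabla_if\,\nabla_ig).
\]
The Glauber kernel is $P=\mathrm{Id}+L/n$. Set $\gamma=1-\rho$. The next two lemmas are proved in Section~\ref{s:lemmas}. The first is the main estimate on the potential.

\begin{lem}\label{l:hess}
Let $\Psi_r$ be a partial potential with offsets. For every $r\in\bR$ and $x\in\{\pm1\}^n$ there are vectors $\xi_1,\dots,\xi_n,\zeta$ in a Euclidean space with the following properties.\\
1. For $i\neq l$ we have $\nabla_i\nabla_l\Psi_r(x)=\ip{\xi_i}{\xi_l}-E_{il}$, where for every $i$
\begin{equation}\label{e:hess}
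|\xi_i|^2\le5\rho^2,\qquad\sum_{l\ne i}\ip{\xi_i}{\xi_l}^2\le49\rho^2,\qquad\sum_{l\ne i}|E_{il}|\le1210\rho^2.
\end{equation}
2. $\nabla_i\partial_r\Psi_r(x)=\ip{\xi_i}\zeta$ for every $i$, and $\partial_r^2\Psi_r(x)=|\zeta|^2$.
\end{lem}

\begin{lem}\label{l:bochner}
Let $\nu\propto e^{-H}$ on a discrete cube. Suppose that at every point the second differences of $H$ have the form in Lemma~\ref{l:hess}(1). Then for every $f$,
\[
\nu\big((Lf)^2\big)\ge\gamma\,\cE(f,f)+\nu\Big(\Big|\sum_iv_i(\nabla_if)\,\xi_i\Big|^2\Big).
\]
\end{lem}

For $h\in\bR^n$ write $Z_h(\Psi)=\sum_xe^{-\Psi(x)+\ip hx}$, and let $\nu_h$ be the corresponding probability measure.

\begin{lem}\label{l:mix}
For every partial potential $\Psi$ and every $h\in\bR^n$:\\
1. $\Var_{\nu_h}(f)\le\gamma^{-1}\cE(f,f)$, also after conditioning on any set of coordinates.\\
2. $\KL(\pi P\|\nu_h)\le(1-cn^{-1/\gamma})\KL(\pi\|\nu_h)$ for every law $\pi$, with $c>0$ absolute.\\
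3. For every choice of offsets, $r\mapsto\log Z_h(\Psi_r)$ is concave.
\end{lem}

\begin{proof}
1. A linear term does not change second differences, and \eqref{e:hess} survives restriction to a subcube. So Lemma~\ref{l:bochner} applies. On an eigenfunction it shows that every nonzero eigenvalue of $-L$ is at least $\gamma$.

2. Since $4v_i$ is the conditional variance of $x_i$, part 1 applied to linear functions gives
\begin{equation}\label{e:cov}
\Cov(x)\preceq\gamma^{-1}\diag(\Var x_i)\preceq\gamma^{-1}\mathrm{Id}
\end{equation}
under every field and every conditioning. Let $\nu$ be any such measure, with $k$ free coordinates and marginals $\nu_i$. Let $\Lambda^*$ be the Legendre transform of $u\mapsto\log\nu(e^{\ip ux})$. At $z\in(-1,1)^k$ its Hessian is the inverse covariance of the tilt of $\nu$ with mean $z$. By \eqref{e:cov} this is at least $\gamma\diag((1-z_i^2)^{-1})$.

Now $\diag((1-z_i^2)^{-1})$ is the Hessian of $\sum_i\KL(\pi_i\|\nu_i)$, viewed as a function of the mean $z$ of $\pi$. Both functions vanish to first order at the mean of $\nu$. Hence
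\[
\gamma\sum_i\KL(\pi_i\|\nu_i)\le\Lambda^*(z)\le\KL(\pi\|\nu).
\]
The outer inequality extends to boundary means by continuity.

Let $D_k$ be the conditional relative entropy of $\pi$ with respect to $\nu_h$ given a set of $n-k$ coordinates, averaged over all such sets. The last display and the chain rule give $D_{k-1}\ge(1-\frac1{\gamma k})D_k$ for $k\ge2$. Therefore $D_1\ge cn^{-1/\gamma}D_n$. By convexity and the chain rule, $\KL(\pi P\|\nu_h)\le D_n-D_1$.

3. Let $\nu\propto e^{-\Psi_r+\ip hx}$ and $\varphi=\partial_r\Psi_r$. Solve $-Lf=\varphi-\nu(\varphi)$. By Lemma~\ref{l:hess}(2) and then Lemma~\ref{l:bochner},
\[
\Var\varphi=\cE(f,\varphi)=\nu\Big(\Big\langle\sum_iv_i(\nabla_if)\xi_i,\zeta\Big\rangle\Big)\le\nu\big((Lf)^2\big)^{1/2}\nu(|\zeta|^2)^{1/2}.
\]
Since $\nu((Lf)^2)=\Var\varphi$, we get $\Var\varphi\le\nu(|\zeta|^2)=\nu(\partial_r^2\Psi_r)$. Finally, $\partial_r^2\log Z_h(\Psi_r)=\Var\varphi-\nu(\partial_r^2\Psi_r)$.
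\end{proof}

\section{Proof of Theorem \ref{t:spencer} and Theorem \ref{t:perceptron}(1)}

\subsection{Inductive bound on the tails}

In this section $A$ is fixed and $h\sim\mathcal N(0,s^2\mathrm{Id})$ with $s\in\{0,\rho\}$. The case $s=\rho$ is needed only for the ABP. For a given partial potential, $\E$ and $\bP$ refer to drawing $h$ and then $x\sim\nu_h$. We use Gaussian concentration in the following form: $\E e^{F-\E F}\le e^{s^2\ell^2/2}$ for every $\ell$-Lipschitz function $F(h)$.

\begin{lem}\label{l:subg}
For every partial potential, every level $k$ and every $u\in\bR^n$,
\[
\E e^{\ip ux}\le e^{|u|^2},\qquad \E e^{\ip u{w_k(x)}}\le e^{|u|^2}.
\]
Moreover $\Var_{\nu_h}\ip u{w_k}\le|u|^2$ for every $h$.
\end{lem}

\begin{proof}
Since \eqref{e:cov} holds for every field,
\begin{equation}\label{e:subg}
\nu_h(e^{\ip ux})\le\exp\big(\nu_h(\ip ux)+|u|^2/(2\gamma)\big).
\end{equation}
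Next take $d_j=-\ip{a_j}u$ at level $k$, and write $w=w_k(x)$. Using $(w-u,t)$ as a trial point in \eqref{e:N} gives $\Psi_1\le\Psi-\ip uw+|u|^2/2$. By \eqref{e:stat}, $\partial_r\Psi_r=-\ip uw$ at $r=0$. So Lemma~\ref{l:mix}(3) gives
\[
\nu_h\big(e^{\ip uw-|u|^2/2}\big)\le\frac{Z_h(\Psi_1)}{Z_h(\Psi)}\le\exp\big(\nu_h(\ip uw)\big).
\]
Rescaling $u$ towards zero yields the variance bound.

The means $\nu_h(\ip ux)$ and $\nu_h(\ip uw)$ are odd in $h$. Their gradients in $h$ are covariances with $x$, and so have norm at most $|u|/\gamma$. Gaussian concentration finishes the proof, since $\frac1{2\gamma}+\frac{s^2}{2\gamma^2}\le1$.
\end{proof}

For partial potentials $\Psi\le\Psi'$, define the \emph{cost} $Q(h)=\log\big(Z_h(\Psi)/Z_h(\Psi')\big)\ge0$.

\begin{lem}\label{l:cost}
We have $\E e^Q\le2e^{2\E Q}$. If $\delta:=\E(1-e^{-Q})\le1/4$, then $\E Q\le18\sqrt\delta$.
\end{lem}

\begin{proof}
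Let $\nu_h'$ be the measure for $\Psi'$. Then $\nabla Q=\nu_h(x)-\nu_h'(x)$, and
\[
\KL(\nu'_h\|\nu_h)=Q-\nu'_h(\Psi'-\Psi)\le Q.
\]
The variational formula for relative entropy and \eqref{e:subg} give $-\ip u{\nabla Q}\le Q+|u|^2/(2\gamma)$ for all $u$. Thus $|\nabla Q|^2\le2Q/\gamma$, and $\sqrt Q$ is $1$-Lipschitz.

Put $X=\sqrt Q-\E\sqrt Q$. With $g$ an independent standard Gaussian,
\[
\E e^{2X^2}=\E e^{2gX}\le\E e^{2s^2g^2}\le2.
\]
The first claim follows from $Q\le2\E Q+2X^2$.

For the second claim, $\bP(Q>1)\le2\delta\le1/2$ and $\bP(|X|>1)\le s^2$. Hence $\E\sqrt Q\le2$. Also $\E X^4\le1$, so $\E Q^2\le8(16+1)=136$. On $\{Q\le1\}$ we have $Q\le2(1-e^{-Q})$. Therefore $\E Q\le2\delta+\sqrt{2\delta\cdot136}\le18\sqrt\delta$.
\end{proof}

\begin{defn}
Level $k$ \emph{costs at most $q$} if, for every partial potential whose levels $1,\dots,k-1$ are full, adding any one row to $I_k$ has $\E Q\le q$.
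\end{defn}

The sets $I_k,\dots,I_K$ are arbitrary in this definition. The next two lemmas are the two halves of the induction step.

\begin{lem}\label{l:up}
Suppose that level $k$ costs at most $q$, and $mq\le b_k$. Then for every partial potential whose levels $1,\dots,k$ are full, and every $j\ne0$,
\[
\E\exp\big(\lambda_k(\ip{a_j}x-T_k)/3\big)\le4q^{1/3}.
\]
\end{lem}

\begin{proof}
Let $w,t,p_j$ be the quantities of level $k$ of $\Psi$, and let $b=b_k$. Obtain $\Psi^\circ$ by removing row $|j|$ from $I_k$. Using $(w,t)$ as a trial point for $\Psi^\circ$ gives $\Psi-\Psi^\circ\ge p_j$. By Jensen's inequality,
\[
\nu_h(p_j)\le\log\nu_h(e^{\Psi-\Psi^\circ})=\log\frac{Z_h(\Psi^\circ)}{Z_h(\Psi)}.
\]
Hence $\E p_j\le q$.

Now remove all of level $k$. The cost $Q$ of restoring it is a sum of $m$ one-row costs, so $\E Q\le b$. By \eqref{e:stat} the level is at least $bt$. Thus $\E e^{bt}\le\E e^Q\le2e^{2b}$, and since $b\ge1$ we get $\E e^t\le2e^2$. Lemma~\ref{l:subg} gives $\E e^{\ip{a_j}w}\le e$.

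Finally, $e^{y_j}=p_j\,e^t\,e^{\ip{a_j}w}$. By H\"older's inequality, $\E e^{y_j/3}\le(2e^3q)^{1/3}\le4q^{1/3}$.
\end{proof}

\begin{lem}\label{l:down}
Let $0<r\le\lambda_k$ and $0<q\le1$. Suppose that
\[
\E\exp\big(r(\ip{a_j}x-T_k)\big)\le(q/40)^4
\]
for every $j\neq0$ and every partial potential whose levels $1,\dots,k-1$ are full. Then level $k$ costs at most $q$.
\end{lem}

\begin{proof}
Obtain $\Psi'$ from $\Psi$ by adding row $j$ to $I_k$. Let $(w,t)$ be the minimizer of level $k$ of $\Psi$, and use it as a trial point for $\Psi'$. Since $t\ge0$,
\begin{equation}\label{e:add}
\Psi'-\Psi\le e^{U_j}+e^{U_{-j}},\qquad U_j=\lambda_k(\ip{a_j}x-T_k)-\ip{a_j}w.
\end{equation}
Put $\theta=r/(2\lambda_k)\le1/2$. As $\min(1,e^U)\le e^{\theta U}$, we have
\[
1-e^{-Q}=\nu_h(1-e^{\Psi-\Psi'})\le\nu_h(e^{\theta U_j}+e^{\theta U_{-j}}).
\]
By Cauchy--Schwarz and Lemma~\ref{l:subg}, $\E e^{\theta U_{\pm j}}\le(q/40)^2e^{1/2}$. So $\delta\le(q/20)^2$ in Lemma~\ref{l:cost}, and $\E Q\le q$.
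\end{proof}

\begin{lem}\label{l:induct}
Suppose that $K\ge1$, that level $1$ costs at most $q_1$, and that
\begin{equation}\label{e:cond}
mq_1\le b_1,\qquad\lambda T\ge1600(1+|\log q_1|).
\end{equation}
Then for the full potential $\Phi$,
\[
\bP(\|Ax\|_\infty>T\sqrt n)\le8mq_1^{1/3}\exp\big(-\lambda Tb_1^{1/6}/12\big).
\]
If $s=0$, we also have $Z_0(\Phi)\ge2^ne^{-\rho^2n}$.
\end{lem}

\begin{proof}
For $k\ge2$ let $q_k=64^{1-k}\min(1,q_1)$. Then $mq_k\le b_k$ for all $k$. We show by induction that level $k$ costs at most $q_k$.

Assume this for $k-1$, and put $r=\lambda_{k-1}/3$. Whenever levels $1,\dots,k-1$ are full, Lemma~\ref{l:up} gives
\[
\E\exp\big(r(\ip{a_j}x-T_k)\big)\le4q_{k-1}^{1/3}e^{-r(T_k-T_{k-1})}.
\]
By \eqref{e:cond} and $(3/2)^{k-1}\ge k-1$,
\[
r(T_k-T_{k-1})=\frac{\lambda T}{48}\Big(\frac32\Big)^{k-1}\ge(k-1)(33+5|\log q_1|)\ge\log\big(4q_{k-1}^{1/3}(40/q_k)^4\big).
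\]
So Lemma~\ref{l:down} completes the step.

Now apply Lemma~\ref{l:up} at level $K$. Since $T_K\le T/2$ and $q_K\le q_1$, Markov's inequality gives $\bP(\ip{a_j}x>T)\le4q_1^{1/3}e^{-\lambda_KT/6}$. From $b_{K+1}<1$ we get $\lambda_K\ge\lambda b_1^{1/6}/2$. A union bound over the $2m$ indices proves the first claim.

For the second claim, start from the zero potential and fill the levels in order. The total cost is at most $\sum_kmq_k\le\sum_kb_k\le\rho^2n$.
\end{proof}

\subsection{Bounds on the first level}\label{s:first}

It remains to start the induction in each of the two settings.

\begin{proof}[Proof of Theorem~\ref{t:spencer}]
We prove the tail bound for both values of $s$. Suppose first that $K\ge1$, and put $q_1=b_1/(m+n)<1$. Then $|\log q_1|\le C'\lambda^2$, where $C'$ depends only on $\rho$. For $C$ large, Lemma~\ref{l:subg} gives
\[
\E e^{\lambda(\ip{a_j}x-T_1)}\le e^{\lambda^2-C\lambda^2/8}\le(q_1/40)^4.
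\]
So level $1$ costs at most $q_1$, by Lemma~\ref{l:down}. Condition \eqref{e:cond} also holds for $C$ large. Lemma~\ref{l:induct} bounds the failure probability by $8m\exp(-C\lambda^2b_1^{1/6}/12)$. Here
\[
\lambda^2b_1^{1/6}\ge\max\big(\lambda^2,(\rho^2n/4)^{1/6}\big),\qquad m\le ne^{\lambda^2}.
\]
The failure probability is therefore at most $\exp(-n^{1/6})$ for $C$ large.

If $K=0$, then $\Phi=0$ and $\lambda^2>\rho\sqrt n/2$. Lemma~\ref{l:subg} bounds the failure probability by $2me^{-C^2\lambda^2/4}$, which again suffices.

We now check accessibility. Property (a) is Lemma~\ref{l:mix}(1). Property (c) follows from $\Phi\ge0$ and $Z_0(\Phi)\ge2^ne^{-\rho^2n}$. For (b), if $K\ge1$ then $\lambda^2\le\sqrt n$, so $\log m=O(\sqrt n)$. Taking $w=0$ in \eqref{e:Phi} gives, on the cube,
\[
\Phi\le\sum_kb_k\big(\log(3m)+\lambda_k\sqrt n\big)=O(n^{3/2}).
\]
So $\KL(\pi\|\mu)=O(n^{3/2})$ for every initial law $\pi$. Since $1/\gamma\le1+\veps$, Lemma~\ref{l:mix}(2) and Pinsker's inequality give (b).
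\end{proof}

For small margins the first level is no longer cheap. Log-concavity shows that its cost grows only slowly with $\lambda$.

\begin{lem}\label{l:anderson}
If $s=0$, then level $1$ costs at most $\log(200\lambda)$.
\end{lem}

\begin{proof}
Obtain $\Psi'$ from $\Psi$ by adding row $j$ to $I_1$. Give it offsets with $d_j=-1$, $d_{-j}=1$ and all other entries zero. The function $Z_0(\Psi'_r)$ is log-concave in $r$, and it is even by the symmetry $x\mapsto-x$. So it is largest at $r=0$.

Let $Y=\ip{a_j}{\lambda x-w_1(x)}$, with $w_1$ taken from $\Psi$. As in \eqref{e:add}, $\Psi'_r-\Psi\le2\cosh(Y-r)$. Under the measure $\nu_0$ of $\Psi$, the variable $Y$ has mean zero. By \eqref{e:cov} and Lemma~\ref{l:subg}, its standard deviation is at most $\lambda/\sqrt\gamma+1$. Thus $\nu_0(|Y|\le5\lambda)\ge3/4$. Averaging over $r\in[-6\lambda,6\lambda]$ gives
\[
\frac{Z_0(\Psi')}{Z_0(\Psi)}\ge\frac1{12\lambda}\int_{-6\lambda}^{6\lambda}\nu_0\big(e^{-2\cosh(Y-r)}\big)\,dr\ge\frac34\cdot\frac{2e^{-2\cosh1}}{12\lambda}\ge\frac1{200\lambda}.\qedhere
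\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:perceptron}(1)]
Take $s=0$. Choose $\lambda\ge1$ so that $q_1=\log(200\lambda)$ satisfies $\lambda\kappa\ge1600(1+\log q_1)$. As $\kappa\to0$, this is possible with $\lambda=\kappa^{-1+o(1)}$. Put $\tilde\alpha=\rho^2/(4\lambda^4q_1)$. Then $m\le\tilde\alpha n$ gives \eqref{e:cond}, and $b_1$ is a fixed multiple of $n$. Lemmas~\ref{l:anderson} and~\ref{l:induct} give the tail bound. Accessibility follows as in the previous proof.
\end{proof}

\subsection{Proofs of Lemmas}\label{s:lemmas}

\subsubsection{Proof of Lemma \ref{l:hess}}

We first treat one level, with parameters $\lambda=\lambda_k$ and $b=b_k$, at an arbitrary $y$. Sums over $j$ run over $J$. Put $\sigma=\lambda\sqrt{b/n}$. Then $\sigma\le\lambda\sigma=2^{-k}\rho\le10^{-3}$.

Suppose that $y$ changes to $y+d$. Write $(w+\omega,t+\tau)$ for the new minimizer and $p_j(1+\eta_j)$ for the new weights. By \eqref{e:stat},
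\begin{equation}\label{e:resp}
\log(1+\eta_j)=d_j-\ip{a_j}\omega-\tau,\qquad\omega=\sum_jp_j\eta_ja_j,\qquad\sum_jp_j\eta_j=0.
\end{equation}
Define the response vector $\xi=\big((\sqrt{p_j}\,\eta_j)_j,\ \omega\big)\in\bR^J\times\bR^n$. Flipping $x_i$ corresponds to $d_j^i=-2\lambda x_ia_{j,i}$. We write $\eta^i,\omega^i,\tau^i,\xi_i$ for the response to this change.

\medskip\noindent\emph{Step 1: one flip.} We claim that
\begin{equation}\label{e:one}
|\eta^i_j|\le1/10\ \text{ for all }j,\qquad|\xi_i|^2\le5\sigma^2.
\end{equation}
Drop the index $i$. Multiply the first equation of \eqref{e:resp} by $p_j\eta_j$ and sum over $j$:
\[
W:=\sum_jp_j\eta_j\log(1+\eta_j)+|\omega|^2=\sum_jp_j\eta_jd_j\le\frac{2\lambda}{\sqrt n}\sum_jp_j|\eta_j|.
\]
Apply Pinsker's inequality, in both directions, to the probability vectors $p/b$ and $p(1+\eta)/b$. It gives $(\sum_jp_j|\eta_j|)^2\le bW$. Hence $W\le4\sigma^2$ and $|\omega|\le2\sigma$.

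Since $b\ge1$, we also have $|d_j|\le2\sigma$. So $|d_j-\ip{a_j}\omega|\le4\sigma$ for every $j$. As $\sum_jp_j\eta_j=0$, some $\eta_j$ is nonnegative and some is nonpositive. This forces $|\tau|\le4\sigma$. Thus $|\log(1+\eta_j)|\le8\sigma$, which gives $|\eta_j|\le1/10$. Then $\eta_j\log(1+\eta_j)\ge\eta_j^2/1.1$, so $|\xi|^2\le1.1W\le5\sigma^2$.

\medskip\noindent\emph{Step 2: linear combinations of flips.} Let $V=\max_j(\sum_i(\eta^i_j)^2)^{1/2}$. We claim that
\begin{equation}\label{e:many}
V\le11\lambda,\qquad\Big|\sum_iz_i\xi_i\Big|\le3\lambda\ \text{ for every unit vector }z\in\bR^n.
\end{equation}
Put $r^i_j=\eta^i_j-\log(1+\eta^i_j)$, so that $0\le r^i_j\le(\eta^i_j)^2$. A bar denotes the combination with coefficients $z_i$; for example, $\bar\eta_j=\sum_iz_i\eta^i_j$. By \eqref{e:resp},
\begin{equation}\label{e:lin}
\bar\eta_j+\ip{a_j}{\bar\omega}+\bar\tau=\ip{a_j}u+\bar r_j,
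\end{equation}
where $u_i=-2\lambda x_iz_i$ and $|u|=2\lambda$. By Cauchy--Schwarz, $\bar r_j^{\,2}\le V^2\sum_iz_i^2(\eta^i_j)^2$. So \eqref{e:one} gives
\[
|\bar r_j|\le V/10,\qquad\Big(\sum_jp_j\bar r_j^{\,2}\Big)^{1/2}\le\sqrt5\,\sigma V\le V/40.
\]
Multiply \eqref{e:lin} by $p_j\bar\eta_j$ and sum. This gives $|\bar\xi|^2=\ip{\bar\omega}u+\sum_jp_j\bar\eta_j\bar r_j$, and therefore $|\bar\xi|\le2\lambda+V/40$.

Returning to \eqref{e:lin} and using $|\bar\omega|\le|\bar\xi|$, we find $|\bar\eta_j+\bar\tau|\le4\lambda+V/8$ for every $j$. Averaging with weights $p_j/b$ gives the same bound for $|\bar\tau|$. Hence $|\bar\eta_j|\le8\lambda+V/4$. Maximizing over $z$ and $j$ yields $V\le8\lambda+V/4$. Both parts of \eqref{e:many} follow.

\medskip\noindent\emph{Step 3: second differences.} Fix $i\ne l$, and define $E_{il}$ by
\[
M(y+d^i+d^l)-M(y+d^i)-M(y+d^l)+M(y)=\ip{\xi_i}{\xi_l}-E_{il}.
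\]
We claim that
\begin{equation}\label{e:err}
0\le E_{il}\le2\sum_jp_j(\eta^i_j)^2(\eta^l_j)^2.
\end{equation}
For $y+d^i+d^l$ use the trial point $w^*=w+\omega^i+\omega^l$, $t^*=t+\tau^i+\tau^l$. The exponential terms of \eqref{e:N} then equal $P_j=p_j(1+\eta^i_j)(1+\eta^l_j)$. Let $N^*$ be the value of $N$ there. Expanding,
\[
N^*-M(y+d^i)-M(y+d^l)+M(y)=\ip{\omega^i}{\omega^l}+\sum_jp_j\eta^i_j\eta^l_j=\ip{\xi_i}{\xi_l}.
\]
So $E_{il}=N^*-M(y+d^i+d^l)\ge0$.

For the upper bound put $R_j=p_j(1+\eta^i_j+\eta^l_j)>0$. Then $\sum_jR_j=b$ and $\sum_jR_ja_j=w^*$. Move the trial point by any $(w',t')$, and let $\ell_j=\ip{a_j}{w'}+t'$. The change in $N$ is
\[
\frac{|w'|^2}2+\sum_j\big(R_j\ell_j+P_j(e^{-\ell_j}-1)\big)\ge-\sum_j\Big(R_j\log\frac{R_j}{P_j}-R_j+P_j\Big)\ge-\sum_j\frac{(R_j-P_j)^2}{P_j}.
\]
The first inequality minimizes each term over $\ell_j$, and the second uses $\log a\le a-1$. Since $P_j-R_j=p_j\eta^i_j\eta^l_j$ and $P_j\ge p_j/2$, we obtain \eqref{e:err}.

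\medskip\noindent\emph{Step 4: summing the levels.} With $\rho_k=\lambda\sigma=2^{-k}\rho$, the bounds \eqref{e:one}, \eqref{e:many} and \eqref{e:err} give
\[
|\xi_i|^2\le5\rho_k^2,\qquad\Big(\sum_l\ip{\xi_i}{\xi_l}^2\Big)^{1/2}\le3\lambda\sqrt5\,\sigma\le7\rho_k,\qquad\sum_{l\neq i}E_{il}\le2V^2|\xi_i|^2\le1210\rho_k^2.
\]
Concatenate the vectors $\xi_i$ over the levels and add the errors. Since $\sum_k\rho_k\le\rho$, part 1 follows.

For part 2, work at the level that carries the offsets $rd$. Let $\dot\eta,\dot\omega,\dot\tau$ be the derivatives of the response in direction $d$. Put $\zeta=((\sqrt{p_j}\,\dot\eta_j)_j,\dot\omega)$ at this level, and $\zeta=0$ at the others. Differentiating \eqref{e:resp} gives $d_j=\dot\eta_j+\ip{a_j}{\dot\omega}+\dot\tau$. It also shows that $(\dot\eta,\dot\omega)$ satisfies the two linear equations in \eqref{e:resp}. By \eqref{e:stat}, $\partial_r\Psi_r=\sum_jd_jp_j$. Therefore
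\[
\nabla_i\partial_r\Psi_r=\sum_jd_jp_j\eta^i_j=\ip{\xi_i}\zeta,\qquad\partial_r^2\Psi_r=\sum_jd_jp_j\dot\eta_j=|\zeta|^2.
\]
This proves the lemma.\qed

\subsubsection{Proof of Lemma \ref{l:bochner}}

Expand $(Lf)^2=\sum_{i,l}c_ic_l\nabla_if\,\nabla_lf$. Summing over the two ends of each edge shows that $\nu(c_i^2(\nabla_if)^2)=\nu(v_i(\nabla_if)^2)$. So the terms with $i=l$ contribute $\cE(f,f)$.

Fix $i\ne l$ and a square $x,x^i,x^l,x^{il}$, with masses $\pi_0,\pi_1,\pi_2,\pi_3$ in this order. The sum of $\nabla_if\,\nabla_lf$ over the four corners equals $(\nabla_i\nabla_lf)^2\ge0$. The number
\[
R=\frac{\pi_0\pi_1\pi_2\pi_3(\pi_0+\pi_1+\pi_2+\pi_3)}{(\pi_0+\pi_1)(\pi_0+\pi_2)(\pi_1+\pi_3)(\pi_2+\pi_3)}
\]
is the same from every corner. Subtracting $R$ from the weight $\nu(x)c_i(x)c_l(x)$ at each corner can therefore only decrease the sum. With $\Delta_{il}=\nabla_i\nabla_lH(x)$, a direct computation gives
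\[
1-\frac R{\nu(x)c_i(x)c_l(x)}=\frac{\pi_1\pi_2-\pi_0\pi_3}{(\pi_1+\pi_3)(\pi_2+\pi_3)}=(1-e^{-\Delta_{il}})(1-c_l(x^i))(1-c_i(x^l)).
\]
Write this quantity as $(1-c_i(x))(1-c_l(x))B_{il}(x)$, and put $g_i=v_i\nabla_if$. We have shown that
\begin{equation}\label{e:boch}
\nu\big((Lf)^2\big)\ge\cE(f,f)+\nu\Big(\sum_{i\ne l}B_{il}\,g_ig_l\Big).
\end{equation}

By \eqref{e:hess}, $(\sum_{l\neq i}\Delta_{il}^2)^{1/2}\le7\rho+1210\rho^2\le9\rho$. We have $1-c_l=(1+e^{-\nabla_lH})^{-1}$, and the logarithm of the logistic function is $1$-Lipschitz. So each of the ratios
\[
\frac{1-c_l(x^i)}{1-c_l(x)},\qquad\frac{1-c_i(x^l)}{1-c_i(x)},\qquad\frac{1-e^{-\Delta_{il}}}{\Delta_{il}}
\]
lies between $e^{-|\Delta_{il}|}$ and $e^{|\Delta_{il}|}$, the last being read as $1$ when $\Delta_{il}=0$. It follows that $|B_{il}-\Delta_{il}|\le4\Delta_{il}^2$. Hence
\[
\sum_{l\ne i}\big|B_{il}-\ip{\xi_i}{\xi_l}\big|\le(1210+324)\rho^2.
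\]
The matrix $B$ is symmetric, and $|\xi_i|^2\le5\rho^2$. Therefore
\[
\sum_{i\ne l}B_{il}\,g_ig_l\ge\Big|\sum_ig_i\xi_i\Big|^2-1539\rho^2\sum_ig_i^2.
\]
Finally $v_i\le1/4$ gives $\nu(\sum_ig_i^2)\le\cE(f,f)/4$, and $1539\rho^2/4\le\rho$. Substituting into \eqref{e:boch} proves the lemma.\qed

\section{Proof of Theorem \ref{t:perceptron}(2)}

\subsection{Alignment with the field}

\begin{lem}\label{l:align}
Fix $A$, take the potential $\Phi$, and let $s=\rho$. There is $c_2=c_2(\rho)>0$ such that for every $D\subset[n]$,
\[
\bP\Big(\sum_{i\in D}\sgn(h_i)x_i<c_2|D|\Big)\le3e^{-c_2|D|}.
\]
\end{lem}

\begin{proof}
We can write $\nu_h(x_i)=\tanh(h_i+\beta_i)$, where $\beta_i$ depends only on the other coordinates of $h$. Then $\tanh\beta_i$ is the value of $\nu_h(x_i)$ at $h_i=0$. It is odd in those coordinates, and $\gamma^{-1}$-Lipschitz by \eqref{e:cov}. So $\E\tanh^2\beta_i\le\rho^2/\gamma^2$, and $\bP(|\beta_i|\le1)\ge1/2$. Hence
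\[
\E\big[\sgn(h_i)\nu_h(x_i)\big]=\tfrac12\E\big[\tanh(\beta_i+|h_i|)-\tanh(\beta_i-|h_i|)\big]\ge c_1
\]
for some $c_1=c_1(\rho)\in(0,1)$.

Choose $\delta$ with $\bP(|h_i|\le\delta)=c_1/8$, and let $\psi(a)=\max(-1,\min(1,a/\delta))$. The function
\[
F(h)=\sum_{i\in D}\psi(h_i)\nu_h(x_i)
\]
has mean at least $7c_1|D|/8$. By \eqref{e:cov} it is $(\delta^{-1}+\gamma^{-1})\sqrt{|D|}$-Lipschitz. We apply Gaussian concentration to $F$, and Hoeffding's inequality to the number of $i\in D$ with $|h_i|\le\delta$. Except with probability $2e^{-c_2|D|}$, we get $F\ge3c_1|D|/4$, and that number is at most $c_1|D|/4$.

For such $h$, the sum $\sum_{i\in D}\sgn(h_i)x_i$ has $\nu_h$-mean at least $c_1|D|/2$. By \eqref{e:subg}, it falls below $c_1|D|/4$ with probability at most $\exp(-\gamma c_1^2|D|/32)$. Taking $c_2$ small proves the lemma.
\end{proof}

\subsection{Bounds on the margins}

Let $A,\chi,h$ be as in Section~\ref{s:abp}, and assume $m\le n$. A given column of $A$ with $z>0$ zeros arises from exactly two columns of $G$, one for each sign $\chi_i$. Each of them produces it with probability $\binom{(m+z)/2}z^{-1}$. If $z=0$, then $\chi_i$ is a fair coin. So $\chi$ is uniform and independent of $A$. Consequently $h\sim\mathcal N(0,\rho^2\mathrm{Id})$ is independent of $A$, and $\sgn(h_i)=\chi_i$.

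With $D_j=\{i:A_{ji}=0\}$, we have
\[
(Gx)_j=(Ax)_j+\sum_{i\in D_j}\sgn(h_i)x_i.
\]
The size $|D_j|$ is binomial with $n$ trials and success probability $\E|S_1|/m\ge1/\sqrt{3m}$; the inequality follows from $\E S_1^2=m$ and $\E S_1^4\le3m^2$. By the Chernoff bound, all $|D_j|$ are at least $n/(2\sqrt m)$, except with probability $me^{-\Omega(\sqrt n)}$.

Condition on $A$. Apply Lemma~\ref{l:align} to each $D_j$, and use the tail bound of Section~\ref{s:first} with $s=\rho$ and $\lambda\le2$. Except with probability $\exp(-n^{1/6})+4me^{-\Omega(\sqrt n)}$,
\[
\min_j(Gx)_j\ge\Big(\frac{c_2}2\sqrt{\frac nm}-2C\Big)\sqrt n.
\]
The right side is at least $\kappa\sqrt n$ when $m\le cn/(1+\max(\kappa,0))^2$ and $c$ is small. By Markov's inequality, $\mu(S(G))\ge1-\exp(-n^{1/7})$ with probability tending to one.

It remains to check accessibility. With probability tending to one, $\|h\|_1\le\rho n$. Properties (a) and (b) then follow as in Section~\ref{s:first}, because Lemma~\ref{l:mix} allows any field. Since $\Phi$ is even, $Z_h(\Phi)\ge Z_0(\Phi)\ge2^ne^{-\rho^2n}$. Thus $\max_x\mu(x)\le2^{-n}e^{2\rho n}$, which gives (c).\qed

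\subsection{Proof of the Corollary}

\begin{proof}[Proof of Corollary~\ref{c:cluster}]
Start the dynamics at $X_0\sim\mu$ and run it for $n^3$ steps. By the tail bound and a union bound, with probability $1-o(1)$ every state visited meets the discrepancy bound. In that case the first and last states lie in the same cluster. By property (b), their joint law is within $o(1)$ of $\mu\otimes\mu$. Hence
\[
\max_{\cC}\mu(\cC)\ge\sum_{\cC}\mu(\cC)^2=1-o(1),
\]
where $\cC$ ranges over the clusters. Let $\cC$ attain the maximum. Then $-\cC$ is a cluster of the same measure, so $-\cC=\cC$. Property (c) gives the bound on $|\cC|$.
\end{proof}

\end{document}
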